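\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\Lie}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[$\kappa$-solutions and equality in the Harnack estimate]{Noncompact $\kappa$-solutions of the Ricci flow and equality in Hamilton's Harnack estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\kappa$-solutions of the Ricci flow in arbitrary dimension, with no assumption on their asymptotic shrinkers. We prove that the universal cover of every $\kappa$-solution is the product of a compact ancient solution and a steady gradient Ricci soliton. In particular, a noncompact $\kappa$-solution with positive curvature operator attains equality in Hamilton's Harnack estimate at every point. As a consequence, Perelman's compactness theorem for three-dimensional $\kappa$-solutions holds in all dimensions.
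\end{abstract}
\maketitle

\section{Introduction}

In \cite{CZ}, H.-D. Cao and M. Zhu obtained Li-Yau-Hamilton estimates for the fast diffusion equation and for
\begin{equation}\label{forced}
\frac{\partial u}{\partial t}=\Delta u+Ru
\end{equation}
on complete Ricci flows with nonnegative curvature operator. These rest on Hamilton's matrix Harnack estimate \cite{H93a}, whose trace on an ancient solution reads
\begin{equation}\label{trace}
\frac{\partial R}{\partial t}+2\ip{\nabla R}{X}+2Rc(X,X)\geq0 .
\end{equation}
This estimate is modelled on steady gradient solitons: if $Rc=\nabla^2f$, equality holds for $X=\nabla f$. A main purpose of it is to recognize singularity models as solitons, which Hamilton \cite{H93b} did for eternal solutions whose scalar curvature attains its space-time maximum. In this paper we show that, for noncollapsed solutions, noncompactness alone forces equality.

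Following Perelman \cite{P}, a \emph{$\kappa$-solution} is a complete nonflat Ricci flow $(M^n,g(t))$, $t\in(-\infty,0]$, with bounded nonnegative curvature operator, in which every ball of radius $s$ with $|Rm|\leq s^{-2}$ has volume at least $\kappa s^n$. If the curvature bound is replaced by the validity of the matrix Harnack estimate, we speak of a \emph{$\kappa$-solution with Harnack}, as in \cite{C+}. This class contains the $\kappa$-solutions and their nonflat pointed limits.

In dimension three, Perelman \cite[11.7]{P} proved that $\kappa$-solutions form a compact set modulo scaling, and he conjectured that a noncompact one with positive curvature is the Bryant soliton. The conjecture was proved by Brendle \cite{B13,B20}; see also Bamler-Kleiner \cite{BK}. In higher dimensions, solutions asymptotic to $S^{n-1}\times\R$ are understood through the work of Brendle-Naff \cite{BN} and Hebbar \cite{Heb}. Boundedness of the curvature was obtained under isotropic pinching by Cho-Li \cite{CL}, and the K\"ahler case was settled by Y. Li \cite{Li}.

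Beyond these cases there are continuous families of noncollapsed steady solitons, found by Lai \cite{Lai} and Chan-Lai-Lee \cite{CLL}. Haslhofer \cite{Has} conjectured a classification of four-dimensional $\kappa$-solutions. For those already known to be steady solitons, it is treated in recent preprints of Fang \cite{F1,F2} and Deng \cite{D}. Bamler-Lai \cite{BL2} study ancient flows asymptotic to a round cylinder $S^k\times\R^{n-k}$. For the mean curvature flow, the corresponding classification is due to Choi-Haslhofer \cite{CH} in $\R^4$ and to Bamler-Lai \cite{BL1} in general.

Our main result holds in every dimension and for every asymptotic shrinker.

\begin{theorem}\label{main}
The universal cover of a $\kappa$-solution with Harnack is the product of a compact ancient solution and a complete steady gradient Ricci soliton. Here either factor may be a point, and the soliton may be flat. In particular, the curvature is bounded.
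\end{theorem}

Pointed limits of $\kappa$-solutions were known to exist in all dimensions, but they were not known to have bounded curvature; see \cite[Chapter 20]{C+}. Theorem \ref{main} removes this obstacle.

\begin{theorem}\label{compact}
Let $n\geq2$ and $\kappa>0$. Every sequence of pointed $n$-dimensional $\kappa$-solutions $(M_i,g_i(t),x_i)$ with $R(x_i,0)=1$ has a subsequence converging smoothly to a $\kappa$-solution.
\end{theorem}

Both theorems follow from a more precise statement in the irreducible case.

\begin{theorem}\label{irred}
Let $(M^n,g(t))$ be a simply connected, irreducible, noncompact $\kappa$-solution with Harnack. Then:
\begin{enumerate}
\item[(a)] it has positive curvature operator, and its asymptotic shrinker is $S^{n_1}\times\dots\times S^{n_r}\times\R^m$ with all $n_j\geq2$;
\item[(b)] $SO(n_1+1)\times\dots\times SO(n_r+1)$ acts effectively by isometries of the flow;
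\item[(c)] $r\leq m$, and the flow is a steady gradient Ricci soliton.
\end{enumerate}
\end{theorem}

\begin{remark}
We classify neither the solitons nor the compact factors. For $n=3$, Theorem \ref{irred} and \cite{B13} give another proof of Perelman's conjecture. For $n=4$, Theorem \ref{main} reduces the irreducible noncompact case of Haslhofer's conjecture to the case of solitons.
\end{remark}

The proof starts from equation \eqref{forced}. Since $2Rc\leq Rg$, the norm of a solution of the linearized Ricci flow is a subsolution of \eqref{forced}, and \eqref{forced} preserves total mass. Noncollapsing makes the inequality strict in the tip regions. This yields a weighted $L^p$ estimate with $p$ close to $1$, which controls these regions without identifying them.

Three difficulties remain. The asymptotic shrinker could be a quotient, which we exclude by a min-max argument for loops. It could have a symmetric factor other than a sphere, which we exclude by a Bochner formula. Finally, it may have $r\geq2$ spherical factors. The linearized flow can then have $r$ independent solutions that decay like $Rc$, and we must show that all of them are Hessians. We deduce this from a lemma on concave functions whose gradients form obtuse angles.

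Several of our tools have a history. The use of the Lichnerowicz equation and of approximate Killing fields follows Anderson-Chow \cite{AC} and Brendle \cite{B13,B20}. The weighted estimate is in the spirit of Davies \cite{Da}, and Section 4 adapts L. Simon's three-annulus method \cite{S}. The loop argument is modelled on Klingenberg's use of Morse theory, and the Bochner formula is that of Gallot-Meyer \cite{GM}.

The weighted estimate is proved in Section 2 and applied to linear equations in Section 4. Parts (a), (b) and (c) of Theorem \ref{irred} are proved in Sections 3, 5 and 6, respectively.

\section{A weighted estimate for the heat equation with potential}

Throughout, $(M,g(t))$ is a $\kappa$-solution with Harnack, $\tau=-t$ and $\Box=\partial_t-\Delta$. Constants may depend on the flow. Let $\ell(x,\tau)$ be the reduced distance based at a fixed point at time $0$. It is locally Lipschitz, and
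\begin{gather}
2\ell_\tau+|\nabla\ell|^2=R-\frac\ell\tau,\qquad |\nabla\ell|^2+R\leq\frac{3\ell}\tau,\qquad \min_M\ell(\cdot,\tau)\leq\frac n2,\label{l1}\\
d_{g(-\tau)}(x,y)^2\leq C\tau\,(1+\ell(x,\tau)+\ell(y,\tau)).\label{l2}
\end{gather}
See \cite[\S7, 11.2]{P}, \cite[Chapter 9]{MT} and \cite{Ye}. The basic theory of $\ell$ requires only a lower Ricci bound \cite{Ye}. An upper curvature bound enters the proofs of \eqref{l1}, \eqref{l2} and Theorem \ref{shrinker} below only through \eqref{trace}.

We let $p_\tau$ be a minimum point of $\ell(\cdot,\tau)$. By \eqref{l2}, $\int_Me^{-c\ell}\leq C_c\tau^{n/2}$ for every $c>0$. Consider the parabolic ball of radius $c\sqrt{\tau/(1+\ell)}$ about any point. On it $\ell$ varies by a bounded amount, and the flow rescaled to unit size has bounded geometry. Interior estimates will always be applied on such balls.

Let $D_t$ be the time derivative in Uhlenbeck's moving frames. We consider the equations
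$$\mathrm{(H)}\ \ \Box b=0,\qquad \mathrm{(V)}\ \ D_tY=\Delta Y,\qquad \mathrm{(L)}\ \ D_th_{ab}=\Delta h_{ab}+2R_{acbd}h_{cd}$$
for functions, vector fields and symmetric tensors. The tensor $Rc$ solves (L). If $b$ solves (H) then $\nabla b$ solves (V), and if $Y$ solves (V) then $\Lie_Yg$ solves (L); see \cite{B20}.

If $h$ is diagonal with eigenvalues $h_a$, and $K_{ac}\geq0$ are the sectional curvatures, then $\sum K_{ac}h_ah_c\leq\sum R_{aa}h_a^2$. So for a solution $u$ of any of the three equations, $v=\sqrt{|u|^2+1}$ satisfies
\begin{equation}\label{sub}
\Box v\leq Vv,\qquad V=2\lambda_{\max}(Rc)\leq R .
\end{equation}
We call $u$ \emph{tame} if $|u|\leq C_\eps e^{\eps\ell}$ for every $\eps>0$, locally uniformly in $\tau$.

\begin{lemma}\label{energy}
Let $v>0$ be smooth and tame, with $\Box v\leq Vv$ for some function $0\leq V\leq CR$. Let $1<p\leq2$, and let $\theta(\tau)\in(0,\frac{p-1}p]$ be Lipschitz. Then, in the integrated sense,
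$$\frac d{dt}\int_Mv^pe^{-\theta\ell}\leq\int_M\Big[pV-\Big(1-\frac\theta2\Big)R+\Big(\theta'-\frac\theta{2\tau}\Big)\ell\Big]v^pe^{-\theta\ell}.$$
\end{lemma}

\begin{proof}
Put $w=v^{p/2}$. Then $\Box w^2\leq pVw^2-\frac{4(p-1)}p|\nabla w|^2$. Integrating by parts, we bound the left side by
$$\int_M\Big[(pV-R+\theta\ell_\tau+\theta'\ell)w^2+2\theta w\ip{\nabla w}{\nabla\ell}-\frac{4(p-1)}p|\nabla w|^2\Big]e^{-\theta\ell}.$$
Now use $2\theta w\ip{\nabla w}{\nabla\ell}\leq\frac\theta2w^2|\nabla\ell|^2+2\theta|\nabla w|^2$ and the identity in \eqref{l1}. To justify the computation, insert $\chi^2$, where $\chi$ is a cut-off function for a $g(0)$-ball of radius $s$, so that $|\nabla\chi|_{g(t)}\leq C/s$. The unused half of the gradient term reduces the error to $Cs^{-2}\int v^pe^{-\theta\ell}$, which tends to zero as $s\to\infty$.
\end{proof}

\begin{lemma}\label{split}
If $M$ is simply connected, the flow is the product of a Euclidean space and irreducible $\kappa'$-solutions with Harnack, for some $\kappa'>0$.
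\end{lemma}

\begin{proof}
By Hamilton's strong maximum principle \cite{H86}, the image of $Rm$ is the holonomy algebra, and its rank is nondecreasing in $t$. So the rank is constant for $t\leq-T$, for some $T$, and on this interval the de Rham decomposition does not depend on time.

Let $\Pi$ be the projection onto a factor. Using Dirichlet problems on an exhaustion, continue $\Pi$ to a bounded solution of $D_t\Pi=\Delta\Pi$ for $t<0$. Then $\nabla\Pi$ is tame, and $(D_t-\Delta)\nabla\Pi=Rm*\nabla\Pi$ by the commutation formula in \cite{H93a}. Apply Lemma \ref{energy} to $\sqrt{|\nabla\Pi|^2+\eps}$ with $p=2$ and $\theta=\frac14(T/\tau)^\beta$. For $\beta=\beta(n)$ large the bracket is nonpositive, so $\nabla\Pi=0$ as long as $\theta\leq\frac12$. Repeating this, we see that $\Pi$ is parallel, and hence time-independent, for all $t$.

The matrix Harnack estimate passes to the factors. Suppose $|Rm|\leq s^{-2}$ on a ball of radius $s$ in one factor at time $t$. Since $\partial_tR\geq0$, the metric on this ball at time $t-s^2$ is comparable, with curvature at most $Cs^{-2}$. By \eqref{l1}, the other factors contain at that time a ball of radius $s$ with $R\leq Cs^{-2}$. Noncollapsing of the product now gives noncollapsing of the factor.
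\end{proof}

\begin{lemma}\label{tip}
Suppose $\ell\to\infty$ and $\tau R\geq c\ell$ along a sequence $(x_i,\tau_i)$. After rescaling by $\ell(x_i,\tau_i)/\tau_i$ about these points, a subsequence converges to a nonflat eternal flow. At each point of the limit, $2Rc<Rg$. Moreover, if $Rc(e,e)>0$, the quadratic form $w\mapsto Rm(e\wedge w,e\wedge w)$ has rank at least two.
\end{lemma}

\begin{proof}
After rescaling, $\tau\to\infty$, and $\ell/\tau\to1$ locally uniformly by \eqref{l1}. So there is a noncollapsed eternal limit with $R\leq3$. Two-dimensional $\kappa'$-solutions are round \cite[11.3]{P}, hence not eternal. By Lemma \ref{split}, the universal cover of the limit has no irreducible factor of dimension two.

Let $\mathfrak h$ be the image of $Rm$. If $2Rc(e,e)=R$ for a unit vector $e$, all sectional curvatures in $e^\perp$ vanish, so $\mathfrak h\subset e\wedge e^\perp$. Being a subalgebra, $\mathfrak h$ is then spanned by one simple bivector. This gives a two-dimensional factor.

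The quadratic form in the statement has rank $\dim\mathfrak he$. If this is one, some irreducible factor is spanned by a holonomy orbit which is a circle. Its holonomy group acts effectively on this circle, so the factor is again two-dimensional.
\end{proof}

We now show that the equations improve Gaussian growth.

\begin{proposition}\label{smooth}
For every sufficiently small $a>0$ there is $C$ with the following property. Let $u$ be a tame solution of {\rm(H)}, {\rm(V)} or {\rm(L)} for $0<\tau\leq T$, with $|u|\leq e^{a\ell}$ at $\tau=T$. Then
$$|u|\leq C(T/\tau)^Ce^{2a\ell}\ \text{ for }\tau\leq T,\qquad |u|\leq C(T/\tau)^Ce^{4a\ell/5}\ \text{ for }\tau\leq T/32 .$$
\end{proposition}

\begin{proof}
Define $p$ close to $1$ by $a=\frac{3\theta_0}{4p}$, where $\theta_0=\frac{p-1}p$. Apply Lemma \ref{energy} to \eqref{sub} with $\theta=\theta_0\max\{(\tau/T)^{1/4},\frac12\}$. The bracket is at most
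$$pV-\Big(1-\frac{\theta_0}2\Big)R-\frac{\theta_0\ell}{8\tau}.$$
Where $24\tau R\leq\ell$, this is nonpositive because $V\leq R$. By Lemma \ref{tip}, there are $\delta>0$ and $C_0$ such that $V\leq(1-\delta)R$ wherever $24\tau R\geq\ell\geq C_0$. There the bracket is nonpositive if $a$ is small. Where $\ell\leq C_0$, it is at most $C/\tau$.

Since $pa<\theta_0$, we obtain $\int v^pe^{-\theta\ell}\leq C(T/\tau)^C\tau^{n/2}$. The local mean value inequality, applied up to the initial time when necessary, gives
$$v\leq C(T/\tau)^C(1+\ell)^{n/2}e^{\theta\ell/p}.$$
Finally, $\theta/p\leq4a/3$ always, and $\theta/p=2a/3$ for $\tau\leq T/16$.
\end{proof}

\section{The asymptotic shrinker}

We recall the description of blow-down limits. Their existence is due to Perelman \cite[11.2]{P}; see \cite{Ye}. Munteanu-Wang \cite{MW} showed that their universal covers are products of compact shrinkers with Euclidean spaces. Compact shrinkers with $Rm\geq0$ are locally symmetric, by \cite{BW} and the holonomy classification.

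\begin{theorem}\label{shrinker}
Let $\tau_i\to\infty$ and $g_i(t)=\tau_i^{-1}g(\tau_it)$. A subsequence of $(M,g_i(t),p_{\tau_i})$ converges smoothly for $t<0$ to a nonflat shrinker
$$\bar M=(N\times\R^m)/\Gamma,\qquad \bar g=\tau g_N+dx^2 .$$
Here $N$ is a simply connected compact symmetric space with $Rc=\frac12g_N$. The reduced distances converge locally uniformly to $\bar\ell=|x|^2/4\tau+\frac12\dim N$.
\end{theorem}

\subsection{The fundamental group}
We first extend the usual distance distortion estimate to geodesics of index one.

\begin{lemma}\label{index}
Given $C_0$, there is $C$ with the following property. Let $\gamma$ be a unit speed geodesic of $g(-\tau)$ of length $L$ and Morse index at most one, with $\ell\leq C_0$ at its endpoints. Then
$$\int_\gamma Rc(\gamma',\gamma')\leq\frac L{4\tau}+\frac C{\sqrt\tau}.$$
\end{lemma}

\begin{proof}
Rescale so that $\tau=1$. Along $\gamma$ we have $R\leq3\ell\leq C(1+L)^2$. So a sequence of counterexamples has $L\to\infty$.

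Let $s_0\leq L$ be maximal such that $\gamma|_{[0,s_0]}$ has index zero. Then $\gamma|_{[s_0,L]}$ has index zero too. For $\phi=\min\{1,s,L-s,L|s-s_0|/B\}$, the second variation formula gives
$$\int\phi^2Rc(\gamma',\gamma')\leq(n-1)(2+2L/B).$$
Take $B=16n$. The two end segments of length one contribute a bounded amount to $\int Rc(\gamma',\gamma')$. Hence the interval $|s-s_0|\leq B/L$ contains a point where $Rc(\gamma',\gamma')\geq cL^2$.

At this point $\ell$ is comparable to $L^2$, so its distance from the endpoints is at least $cL$. Lemma \ref{tip} produces a complete limit geodesic of index at most one. Its Jacobi operator is nonnegative and has rank at least two somewhere. Parallel fields multiplied by a long cut-off function then show that the index is at least two, a contradiction.
\end{proof}

\begin{proposition}\label{pi1}
If $M$ is simply connected, then $\Gamma$ is trivial, and $\bar M$ does not depend on the sequence $\tau_i$.
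\end{proposition}

\begin{proof}
By Myers' theorem and the formula for $\bar\ell$, every homotopy class of loops at the base point of $(\bar M,\bar g(-1))$ has a representative of length less than $A=A(n)$. Let $w(\tau)$ be the infimum of all $w$ such that, in the metric $g(-\tau)$, every loop at $p_\tau$ of length at most $A\sqrt\tau$ contracts through based loops of length at most $w$. It is finite by the Arzel\`a-Ascoli theorem. We claim that, for large $\tau$,
\begin{equation}\label{width}
w(2\tau)\leq2^{1/4}w(\tau)+C\sqrt\tau .
\end{equation}

Let $c$ be a loop at $p=p_{2\tau}$ of $g(-2\tau)$-length at most $A\sqrt{2\tau}$. Choose a regular value $q$ of the map $(\sigma,X)\mapsto\exp_p^{g(-\sigma)}X$ very close to $p$, and a short path $c_1$ from $p$ to $q$. For $\sigma\in[\tau,2\tau]$, let $W(\sigma)$ be the infimum, over homotopies from $c*c_1$ to $c_1$ with fixed endpoints, of the maximal $g(-\sigma)$-length. The relevant curves lie in a compact set, so $W$ is Lipschitz.

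The distance from $p$ to $p_\tau$ in $g(-\tau)$ is at most $C\sqrt\tau$, by \eqref{l1} and \eqref{l2}. Also $g(-\tau)\leq g(-2\tau)$. Move the base point of $c$ to $p_\tau$. By Theorem \ref{shrinker} and a compactness argument, the resulting loop can be shortened to length $A\sqrt\tau$ through loops of length at most $C\sqrt\tau$. Thus $W(\tau)\leq w(\tau)+C\sqrt\tau$.

By Sard's theorem, for almost every $\sigma$ all geodesics from $p$ to $q$ are nondegenerate. Near such a $\sigma$, those of bounded length form finitely many smooth families. If $W(\sigma)$ exceeds the lengths of $c*c_1$ and $c_1$, Morse theory shows that it is the length of a geodesic of index one, and the same holds for nearby $\sigma$. If $W'(\sigma)$ exists, it is therefore the derivative of length along one of these families. That derivative is $\int_\gamma Rc(\gamma',\gamma')$. By Lemma \ref{index},
$$W'\leq\frac W{4\sigma}+\frac C{\sqrt\sigma}\qquad\text{almost everywhere on }\{W>C\sqrt\tau\}.$$
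Integrating proves \eqref{width}.

It follows that $w(\tau)\leq C\sqrt\tau$ along $\tau=2^i$. So the limits along this sequence are simply connected, and by self-similarity so are all limits. There are only finitely many spaces $N\times\R^m$ of dimension $n$. On every time interval $[\tau,2\tau]$ with $\tau$ large, the flow near $p_\tau$ is close to one of them. Overlapping intervals force it to be always the same one.
\end{proof}

\subsection{The compact factors}
From now on, until the proof of Theorem \ref{main}, $M$ is as in Theorem \ref{irred}.

\begin{proof}[Proof of Theorem \ref{irred}(a)]
The metrics are not Einstein, since $M$ is noncompact and $R>0$. By Berger's theorem, the holonomy group for very negative $t$ is $SO(n)$ or $U(n/2)$. Both are transitive on the sphere, so the sectional curvature is positive. Hence $M$ is diffeomorphic to $\R^n$ by the Gromoll-Meyer theorem.

In the K\"ahler case, the K\"ahler forms would be exact. But they would converge to a K\"ahler form on $N\times\R^m$ for which $N$ is a compact complex submanifold, which is impossible. So $Rm>0$ for very negative $t$, and therefore for all $t$.

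Let $N_1$ be an irreducible factor of $N$, of dimension $k$. It embeds in $\R^n$ with trivial normal bundle, so it is spin. By Wolf \cite{W}, a simply connected compact symmetric space with the real cohomology of a sphere is a round sphere or $SU(3)/SO(3)$, and the latter is not spin. So it suffices to show that $b_p(N_1)=0$ for $0<p<k$. Suppose not.

Work in the metrics $g_i(-1)$. For a small graph $u:N_1\to\R^{n-k}$ over a slice $N_1\times\{pt\}$, let $\nu_a$ be the normal frame obtained from the coordinate fields by the Gram-Schmidt process. Consider the equations $\vec H=\sum c_a\nu_a$ and $\int u=0$, with unknown constants $c_a$. Their linearization $(u,c)\mapsto\Delta u-c$ on $\bar M$ is invertible. So there are solutions $\Sigma=\Sigma_i$ converging smoothly to $N_1$. Their second fundamental forms $A_a$ and the derivatives $\nabla^\perp\nu_a$ tend to zero, and $\tr A_a=c_a$.

Endomorphisms act on forms by $A\omega=\sum A_{jl}e^j\wedge\iota_l\omega$. For an orthonormal basis $\Xi_\alpha$ of $\Lambda^2T\Sigma$, put
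$$\mathcal R(\omega)=\sum Rm(\Xi_\alpha,\Xi_\beta)\ip{\Xi_\alpha\omega}{\Xi_\beta\omega},$$
where $Rm$ is the ambient curvature. This is positive for a nonzero $p$-form. If $\omega$ is harmonic on $\Sigma$, the Bochner formula and the Gauss equation give
\begin{equation}\label{bochner}
\int_\Sigma\Big(|\nabla\omega|^2+\mathcal R(\omega)+\sum_a\ip{A_a\omega}{(c_a-A_a)\omega}\Big)=0 .
\end{equation}
Let $\omega^s$ be an $L^2$-orthonormal basis of harmonic $p$-forms. These forms are uniformly bounded. Set
$$\eps_i^2=|c|^2+\sum_s\int_\Sigma\Big(|\nabla\omega^s|^2+\mathcal R(\omega^s)+\sum_a|A_a\omega^s|^2\Big)>0 .$$

By the Codazzi equation,
$$d(A_a\omega)=\pm\sum_{l,\alpha}Rm(e_l\wedge\nu_a,\Xi_\alpha)\,e^l\wedge\Xi_\alpha\omega+A_a*\nabla\omega+\sum_b\nabla^\perp\nu_b*(A_b\omega).$$
We have $Rm\geq0$ and $Rm(e_l\wedge\nu_a,e_l\wedge\nu_a)\to0$. By the Cauchy-Schwarz inequality, the first term is $o(1)\mathcal R(\omega)^{1/2}$. Thus $\|d(A_a\omega^s)\|_{L^2}=o(\eps_i)$. The Hodge star intertwines $A_a$ with $c_a-A_a$, so the same argument applied to $*\omega^s$ gives $\|\delta(A_a\omega^s)\|_{L^2}=o(\eps_i)$. Hence $A_a\omega^s$ is within $o(\eps_i)$ of its harmonic part.

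To compute that part, let $S^{st}$ be the traceless symmetric part of $(e,e')\mapsto\ip{\iota_e\omega^s}{\iota_{e'}\omega^t}$. Since $N_1$ has no parallel traceless symmetric tensor, $\|S^{st}\|_{L^2}\leq C\|\nabla S^{st}\|_{L^2}\leq C\eps_i$. Therefore
$$\int_\Sigma\ip{A_a\omega^s}{\omega^t}=\frac pkc_a\delta_{st}+\int_\Sigma\ip{A_a}{S^{st}}=\frac pkc_a\delta_{st}+o(\eps_i).$$
So $A_a\omega^s=\frac pkc_a\omega^s+o(\eps_i)$ in $L^2$. Summing \eqref{bochner} over $s$ gives
$$\sum_s\int_\Sigma\big(|\nabla\omega^s|^2+\mathcal R(\omega^s)\big)+b_p(N_1)\,\frac pk\Big(1-\frac pk\Big)|c|^2=o(\eps_i^2).$$
This implies $\eps_i^2=o(\eps_i^2)$, a contradiction.
\end{proof}

\section{Ancient solutions of the linear equations}

We now have $\bar M=N_1\times\dots\times N_r\times\R^m$ with $N_j=S^{n_j}$. Let $\gamma_j$ be the metric of $N_j$ and let $\g=\bigoplus\mathfrak{so}(n_j+1)$. Fix a small $a$ as in Proposition \ref{smooth}. On $M$ and on $\bar M$, set
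$$\|u\|_\tau=\sup|u(\cdot,-\tau)|\,e^{-a\ell(\cdot,\tau)}.$$

On $\bar M$, each of (H), (V), (L) has separated solutions $\tau^{\nu+l/2}P(x/\sqrt\tau)\phi$ in the moving frame. Here $P$ is a Hermite polynomial of degree $l$. The section $\phi$ over $N$ is an eigensection, with eigenvalue $\nu$, of $-\Delta_N$, or of $-\Delta_N-2Rm$ in the case of (L). These solutions form an orthogonal basis of $L^2(e^{-\bar\ell})$ at each time. We call $\nu+l/2$ the \emph{exponent}.

On $N_j$, the first spherical harmonics $\vartheta$ have eigenvalue $\frac{n_j}{2(n_j-1)}\in(\frac12,1]$, and higher harmonics have eigenvalue greater than $1$. Among vector fields, the $\nabla\vartheta$ have eigenvalue $\frac1{2(n_j-1)}$, the Killing fields have $\frac12$, and all other eigenvalues exceed $\frac12$. The operator $2Rm$ is the identity on the span of the $\gamma_j$, and is nonpositive on its orthogonal complement. So the solutions with low exponents are as follows, at $\tau=1$.
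\begin{itemize}
\item For (H), exponent at most $\frac12$: the constants, with exponent $0$, and the linear functions of $x$, with exponent $\frac12$.
\item For (V), exponent at most $\frac12$: the affine vector fields on $\R^m$, the fields $\nabla\vartheta$, and $\g$.
\item For (L), exponent at most $0$: the tensors $P(x)\gamma_j$ with $l\leq2$, which have exponent $-1+l/2$; the tensors $dx_adx_b$, with exponent $0$; and the tensors $\vartheta\gamma_j$, where $\vartheta$ lives on any one factor, with exponent in $(-\frac12,0]$.
\end{itemize}

Fix one of the equations, and a number $\mu$ which is not an exponent. Let $\bar\A_\mu$ be the span of the separated solutions with exponent less than $\mu$. Let $\A_\mu$ be the space of tame solutions on $M\times(-\infty,0)$ with $\|u\|_\tau=O(\tau^\mu)$ as $\tau\to\infty$. When passing to the flows $g_i$, we scale solutions so as to preserve pointwise norms, unless stated otherwise.

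\begin{lemma}\label{three}
There are $\Lambda\geq32$ and $\tau_0$ such that, for $\tau\geq\tau_0$ and every tame solution defined from time $-\Lambda^2\tau$ on,
$$\|u\|_{\Lambda^2\tau}\leq\Lambda^\mu\|u\|_{\Lambda\tau}\quad\Longrightarrow\quad\|u\|_{\Lambda\tau}\leq\Lambda^\mu\|u\|_\tau .$$
\end{lemma}

\begin{proof}
Let $T_i\to\infty$ and $\|u_i\|_{T_i}=1$. By Proposition \ref{smooth}, a subsequence of the rescaled solutions converges smoothly for $0<\tau<1$ to a solution $\bar u$ on $\bar M$, with $|\bar u|\leq C\tau^{-C}e^{2a\bar\ell}$. The improved weight $e^{4a\ell/5}$ and \eqref{l2} give
\begin{equation}\label{norms}
\|u_i\|_{\sigma T_i}\to\|\bar u\|_\sigma\qquad\text{for }\sigma\leq1/32 .
\end{equation}

Choose $\eta>0$ so that $[\mu-\eta,\mu+\eta]$ contains no exponent. Write $\bar u=u'+u''$, where $u'\in\bar\A_\mu$ and $u''$ has only higher exponents. For small $\sigma$,
$$\|u''\|_\sigma\leq C\sigma^{\mu+\eta},\qquad \|u'\|_{\sigma^2}\geq c\,\sigma^{\mu-\eta}\|u'\|_\sigma .$$
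The second inequality holds because $\bar\A_\mu$ has finite dimension. The first is clear for the Gaussian $L^2$ norm. It passes to $\|\cdot\|_\sigma$ because $\tau|u''|$ is a subsolution of the heat equation on $\bar M$: by the heat kernel formula and the Cauchy-Schwarz inequality, $|u''|e^{-a\bar\ell}$ at time $-\sigma$ is bounded by a constant times the Gaussian $L^2$ norm at time $-\sigma/a$.

Take $\sigma=1/\Lambda$ small. If $\|\bar u\|_\sigma\geq\sigma^\mu$, the two inequalities give $\|\bar u\|_{\sigma^2}>\sigma^\mu\|\bar u\|_\sigma$. By \eqref{norms}, there is no sequence of counterexamples with $\tau\to\infty$.
\end{proof}

\begin{proposition}\label{linear}
Let $\tau_i\to\infty$.
\begin{enumerate}
\item[(i)] If $0\neq u_i\in\A_\mu$, a subsequence of the rescalings of $u_i/\|u_i\|_{\tau_i}$ converges smoothly to a nonzero element of $\bar\A_\mu$. In particular $\dim\A_\mu\leq\dim\bar\A_\mu$.
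\item[(ii)] For {\rm(H)} and {\rm(V)}, $\dim\A_\mu=\dim\bar\A_\mu$, so every element of $\bar\A_\mu$ is a limit of elements of $\A_\mu$.
\item[(iii)] Let $\mathcal V\subset\A_{\mu'}$ be a subspace with $\mathcal V\cap\A_\mu=0$, equipped with any norm $|\cdot|$. Then $\|u\|_\tau\geq c\tau^\mu|u|$ for $u\in\mathcal V$ and large $\tau$. The normalized limits of elements of $\mathcal V$ involve only exponents greater than $\mu$.
\end{enumerate}
In particular, $\A_\mu$ is constant as $\mu$ varies in an interval free of exponents.
\end{proposition}

\begin{proof}
(i) Apply Lemma \ref{three} with $\mu+\eta$, for small $\eta$. If $\|u\|_{\Lambda\tau}>\Lambda^{\mu+\eta}\|u\|_\tau$ for one $\tau\geq\tau_0$, this persists at all $\Lambda^l\tau$, which is impossible for $u\in\A_\mu$. So $\|u_i\|_{\Lambda^l\tau_i}\leq\Lambda^{l(\mu+\eta)}\|u_i\|_{\tau_i}$ for all $l\geq0$. In particular $\|u_i\|_{\tau_i}\neq0$. By Proposition \ref{smooth} and \eqref{norms}, the limit is ancient, has norm one at $\tau=1$, and grows at most like $\tau^{\mu+\eta}$. It therefore lies in $\bar\A_\mu$. For the dimension bound, take limits of bases that are orthonormal in $L^2$ of a fixed compact region of the rescaled flow.

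(ii) Fix a nonzero cut-off function $\chi\geq0$ on $\bar M$, and let $T_i=\Lambda^i\tau_0$. For $\bar u\in\bar\A_\mu$, let $u_i$ be the bounded solution on $M$ with data $\chi\bar u$ at time $-T_i$, constructed by exhaustion. Its rescalings converge to the solution on $\bar M$ with data $\chi\bar u$. If $\bar u\neq0$, this limit has a nonzero component in $\bar\A_\mu$, since $\int\chi|\bar u|^2e^{-\bar\ell}>0$.

Hence there is a fixed $k$ such that $\|u_i\|_{T_i}<\Lambda^{k\mu}\|u_i\|_{T_i/\Lambda^k}$ for all $\bar u\neq0$ and large $i$. The hypothesis of Lemma \ref{three} holds at one of these $k$ steps, and so at all later ones. Thus $\|u_i\|_{\Lambda^l\tau_0}\leq\Lambda^{l\mu}\|u_i\|_{\tau_0}$ for $l\leq i-k$. Equip these spaces of solutions with the norm $\|\cdot\|_{\tau_0}$. By Proposition \ref{smooth}, they subconverge in this norm to a space of ancient solutions of the same dimension, with growth $O(\tau^\mu)$. The limits are tame, by Proposition \ref{smooth} applied successively with $a,\frac45a,(\frac45)^2a,\dots$.

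(iii) We claim that $\|u\|_{\Lambda\tau}>\Lambda^\mu\|u\|_\tau$ for all nonzero $u\in\mathcal V$ once $\tau$ is large. Otherwise there are unit elements of $\mathcal V$ satisfying the opposite inequality at scales tending to infinity. By Lemma \ref{three} it propagates down to $\tau_0$, and a limit of these elements lies in $\mathcal V\cap\A_\mu$, a contradiction. The claim and Proposition \ref{smooth} give the lower bound. The claim also gives $\|\bar u\|_{\Lambda^{-l}}\leq\Lambda^{-l\mu}$ for normalized limits, which excludes exponents below $\mu$.
\end{proof}

When needed, we indicate the equation by a superscript.

\section{Rotational symmetry}

The tensors $\vartheta\gamma_j$, with $\vartheta$ living on $N_k$ for some $k\neq j$, break the symmetry and are not Lie derivatives. We shall exclude them by showing that they would make the mixed curvatures negative.

\subsection{Decay of the mixed curvature}
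Assume $r\geq2$. On $\bar M$, let $Z=\bigoplus_{j<k}TN_j\wedge TN_k$. This is the top eigenbundle of the Weitzenb\"ock operator on two-forms. It therefore has a canonical counterpart $Z$ on the almost cylindrical regions of $M$. For $0<\eps<\frac12$, define
$$\Theta_\eps(y,\tau)=\tau\min\big\{\tr_{Z'}Rm:\ Z'\subset\Lambda^2T_yM,\ |\Pi_{Z'}-\Pi_Z|\leq\eps\big\},$$
where $\Pi_{Z'}$ is the orthogonal projection. Let $\Omega_\tau=\{\ell(\cdot,\tau)\leq n+3\}$.

\begin{lemma}\label{mixed}
For large $\tau$, $\ I(\tau):=\tau^{-n/2}\int_{\Omega_\tau}\Theta_\eps\leq C_\eps\tau^{-3/4}$.
\end{lemma}

\begin{proof}
It suffices to find $\Lambda$ with $I(\Lambda T)\leq\Lambda^{-3/4}I(T)$ for all large $T$. Rescale so that $T$ becomes $1$. We work for $1\leq\tau\leq\Lambda$ on the domain $D=\{|x|\leq10n\sqrt\Lambda\}$. Constants in this proof do not depend on $\Lambda$.

Recall from \cite{H86} that $D_tRm=\Delta Rm+2Rm^2+\mathcal Q(Rm,Rm)$. Here $\mathcal Q$ is the symmetric bilinear map given by $\mathcal Q(S,S')=\sum s_\alpha\,\mathrm{ad}_{\Xi_\alpha}S'\,\mathrm{ad}_{\Xi_\alpha}^*$ for $S=\sum s_\alpha\Xi_\alpha\otimes\Xi_\alpha$. Let $\Pi$ be the spectral projection of $Rm$ for the eigenvalues that tend to zero. Put $S=(1-\Pi)Rm$ and $\mathcal Bk=2\mathcal Q(S,\Pi k\Pi)$. Then $\mathcal B$ and its adjoint preserve nonnegativity, and
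$$D_tRm\geq\Delta Rm+\mathcal B\,Rm .$$

Solve $-D_tk=\Delta k-Rk+\mathcal B^*k$ on $D$ with zero boundary values. As data at $\tau=1$, take a measurable choice of minimizers $\Pi_{Z'}$ on $\Omega_1$, and zero elsewhere. Then $k\geq0$, and $\int_D\ip k{Rm}$ is nonincreasing in $\tau$, because the boundary term has a favourable sign.

As $T\to\infty$, these solutions subconverge, smoothly for $\tau>1$, to a solution on $\bar M$. There $\mathcal B$ is self-adjoint on symmetric forms on $Z$, preserves them, and satisfies
$$\mathcal B\,\Pi_Z=\frac2\tau\Pi_Z,\qquad \mathcal B(1-\Pi_Z)\leq\frac1\tau(1-\Pi_Z).$$
The initial $Z$-block is at least $\frac12\Pi_Z$ on $\Omega_1$. Compare with the scalar conjugate heat equation on $\bar M$. For large $T$, we get on $\Omega_\Lambda$ at $\tau=\Lambda$
$$\Pi_Zk\Pi_Z\geq c\Lambda^{2-n/2}\Pi_Z,\qquad \tr_{Z^\perp}k\leq C\Lambda^{1-n/2}.$$

Let $Z''$ be spanned by eigenvectors for the $\dim Z$ largest eigenvalues of $k$. Then $k\geq c\Lambda^{2-n/2}\Pi_{Z''}$, and hence $|\Pi_{Z''}-\Pi_Z|^2\leq C/\Lambda$. For large $\Lambda$, $Z''$ is admissible in the definition of $\Theta_\eps$. The monotonicity then gives $c\Lambda I(\Lambda T)\leq I(T)$, which suffices.
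\end{proof}

\subsection{Construction of Killing fields}
Fix a sequence $\tau_i\to\infty$. Write $g_i=g_i(-1)$, $\bar g=\bar g(-1)$ and $U=N\times\{|x|\leq1\}$. In this subsection $\|\cdot\|$ is the norm of $L^2(U,\bar g)$. For small $\eta$, put $\Y=\A^{V}_{1/2+\eta}$ and $\bar\Y=\bar\A^V_{1/2+\eta}$. We view elements of $\Y$ as vector fields on $U$ by restricting them to time $-\tau_i$.

By Proposition \ref{linear}, $\Y$ converges to $\bar\Y$. Interior estimates show that $\Lie_Yg\in\A^L_\eta$ for $Y\in\Y$. Hence any sequence $\Lie_{Y_i}g_i$ with $Y_i\in\Y$ that is bounded in $L^2(U)$ subconverges smoothly to an element of $\bar\A^L_\eta$.

\begin{lemma}\label{korn}
For large $i$ and every vector field $X$ on $U$, there is $Y\in\Y$ with
$$\|X-Y\|_{H^1(U)}+\|\Lie_Yg_i\|\leq C\|\Lie_Xg_i\| .$$
\end{lemma}

\begin{proof}
Let $Y$ be the $L^2$ projection of $X$, and $X'=X-Y$. If the estimate fails along a subsequence, normalize its left side to be $1$, so that $\Lie_{X'}g_i+\Lie_Yg_i\to0$. We may assume $\Lie_Yg_i\to w\in\bar\A^L_\eta$. By Korn's inequality, $X'$ subconverges in $H^1$ to some $\bar X\perp\bar\Y$ with $\Lie_{\bar X}\bar g=-w$.

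Subtracting from $\bar X$ a linear field and fields $\nabla\vartheta$, we may arrange that its Lie derivative is $\sum f_j\gamma_j$, with $f_j$ constant along $N_j$. Taking the trace along $N_j$ and integrating over $N_j$ gives $f_j=0$. So the remaining field is Killing, and $\bar X\in\bar\Y$. Hence $\bar X=0$ and $w=0$, contradicting the normalization.
\end{proof}

\begin{proposition}\label{killing}
Let $\xi_\alpha$ be a basis of $\g$. For every small $\eps>0$ and all large $i$, there are time-independent Killing fields $Y_\alpha$ of the flow with $\|Y_\alpha-\xi_\alpha\|\leq\eps$.
\end{proposition}

\begin{proof}
Among $Y_\alpha\in\Y$ with $\|Y_\alpha-\xi_\alpha\|\leq\eps$, choose those minimizing $\delta_i=\max_\alpha\|\Lie_{Y_\alpha}g_i\|$. Then $\delta_i\to0$. If $\delta_i=0$ and $i$ is large, $\Lie_{Y_\alpha}g$ vanishes identically by Proposition \ref{linear}(i). Then $\partial_tY_\alpha=\Delta Y_\alpha+Rc(Y_\alpha)=0$, and we are done. So suppose $\delta_i>0$ along a subsequence. We may assume
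$$Y_\alpha\to\bar Y_\alpha,\qquad \delta_i^{-1}\Lie_{Y_\alpha}g_i\to w_\alpha=w_\alpha^0+\sum_{j,k}\vartheta_{\alpha,kj}\gamma_j .$$
Here $\bar Y_\alpha$ is Killing, $w^0_\alpha$ is $\g$-invariant, and $\vartheta_{\alpha,kj}$ is a first harmonic on $N_k$. Below, $C$ does not depend on $\eps$. We first arrange that
\begin{equation}\label{bad}
|\vartheta_{\alpha,kj}|\leq C\eps\qquad\text{for }k\neq j .
\end{equation}

\emph{Case 1: $\delta_i\geq\tau_i^{-1/2}$.} By Lemma \ref{mixed}, we may assume $\Theta_\eps(y,\tau_i)/\delta_i\to0$ for almost every $y\in U$. Fix such a $y$ and a unit $z\in Z_y$. There are $z_i\to z'$ with $|z'-z|\leq C\eps$ and $Rm_{g_i}(z_i,z_i)=o(\delta_i)$. Let $\Phi_s$ be the flow of $Y_\alpha$, and let $Rm'$ denote the linearized curvature. For small $s$ of either sign,
$$0\leq(\Phi_s^*Rm_{g_i})(z_i,z_i)=Rm_{g_i}(z_i,z_i)+\int_0^s\big(\Phi_\sigma^*Rm'_{g_i}(\Lie_{Y_\alpha}g_i)\big)(z_i,z_i)\,d\sigma .$$
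Divide by $\delta_i$, let $i\to\infty$, and differentiate at $s=0$. This gives $Rm'(w_\alpha)(z',z')=0$, so $|Rm'(w_\alpha)(z,z)|\leq C\eps$. For $z=e\wedge e'$ with unit vectors $e\in TN_k$ and $e'\in TN_j$,
$$Rm'(w_\alpha)(z,z)=\frac{\vartheta_{\alpha,kj}}{4(n_k-1)}+\frac{\vartheta_{\alpha,jk}}{4(n_j-1)} .$$
The two terms live on different factors, so \eqref{bad} follows.

\emph{Case 2: $\delta_i\leq\tau_i^{-1/2}$.} Let $\Y_0=\{Y\in\Y:\Lie_Yg\in\A^L_{-1/2+2\eta}\}$, and fix a complement $\Y_1$. Write $Y_\alpha=Y^0_\alpha+Y^1_\alpha$. By Proposition \ref{linear}, the Lie derivatives of the two summands are asymptotic to complementary sums of separated solutions. So both have norm at most $C\delta_i$. Part (iii) of that proposition and the definition of $\Y$ give $\|Y\|\leq C\tau_i^{1/2-\eta}\|\Lie_Yg_i\|$ on $\Y_1$. Hence $Y^1_\alpha\to0$. Replace $Y_\alpha$ by $Y^0_\alpha$. This leaves $\bar Y_\alpha$ unchanged. The new $w_\alpha$ are bounded and have exponents at most $-\frac12$, so they are $\g$-invariant.

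We now improve the fields by taking commutators. Write $\bar Y_\alpha=\xi'_\alpha+\zeta_\alpha$, where $\xi'_\alpha\in\g$ and $\zeta_\alpha$ is a Killing field of $\R^m$. Then $|\xi'_\alpha-\xi_\alpha|+|\zeta_\alpha|\leq C\eps$. Since $\g=[\g,\g]$, there are bounded coefficients with $\sum c_\nu^{\alpha\beta}[\xi'_\alpha,\xi'_\beta]=\xi_\nu$. The fields $X_\nu=\sum c_\nu^{\alpha\beta}[Y_\alpha,Y_\beta]$ converge to $\xi_\nu+O(\eps^2)$, and
$$\delta_i^{-1}\Lie_{X_\nu}g_i\to\sum c_\nu^{\alpha\beta}\big(\Lie_{\bar Y_\alpha}w_\beta-\Lie_{\bar Y_\beta}w_\alpha\big).$$
By \eqref{bad}, the right side is $\sum_j\vartheta_j\gamma_j+O(\eps)$, with $\vartheta_j$ a first harmonic on $N_j$. This sum equals $\Lie_{W_\nu}\bar g$ for a fixed field $W_\nu$.

Apply Lemma \ref{korn} to $X_\nu-\delta_iW_\nu$. We get $Y'_\nu\in\Y$ with
$$\|Y'_\nu-\xi_\nu\|\leq C\eps^2+o(1),\qquad \|\Lie_{Y'_\nu}g_i\|\leq C\eps\delta_i .$$
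For small $\eps$ this contradicts the minimality of $\delta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irred}(b)]
Let $\mathfrak k$ be the Lie algebra of vector fields that are Killing for all $g(t)$. Along a subsequence it converges, with its bracket, to an algebra $\bar{\mathfrak k}$ of Killing fields of $\bar M$ of the same dimension. By Proposition \ref{killing}, $\g\subset\bar{\mathfrak k}$.

A semisimple subalgebra persists under small perturbations of the ambient Lie bracket, because $H^2(\g,\bar{\mathfrak k})=0$; see \cite{PR}. So there are homomorphisms $\g\to\mathfrak k$ converging to the inclusion. They integrate to isometric actions of $G=\prod\mathrm{Spin}(n_j+1)$ on $M$, which converge smoothly on compact sets to the standard action on $\bar M$.

As in \cite{Pa}, embed $\bar M$ equivariantly in a Euclidean space, average the embedding with respect to the two actions, and project back to $\bar M$. On any fixed compact region this gives equivariant diffeomorphisms converging to the identity. An isometry that is trivial on an open set is trivial. So the action on $M$ has the same kernel as the standard one.
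\end{proof}

\section{Equality in the Harnack estimate}

\subsection{Concave functions with obtuse gradients}
The following lemma will supply $r$ directions in which the flow does not bend.

\begin{lemma}\label{concave}
Let $B$ be the unit ball in $\R^m$, with a metric sufficiently $C^4$-close to the Euclidean one, and let $|x_0|\leq\frac12$. Let $\rho_1,\dots,\rho_r$ be concave functions on $B$ whose gradients $v_j$ have $C^2$ norm at most one. Assume that at every point the $v_j$ are linearly independent and $\ip{v_j}{v_k}\leq0$ for $j\neq k$. Put $Q_j=-\nabla^2\rho_j(x_0)$ and $Q=\sum Q_j$. Suppose that
$$|v_j(x_0)|\leq\lambda^2,\qquad |Q_jQ_k|\leq\lambda^2\quad(j\neq k),$$
that $d$ eigenvalues of $Q$ are at most $\lambda^2$, and that the others are at least $\lambda^{1/10}$. If $\lambda\leq\lambda_0(m)$, then $d\geq r$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $E_j$ be the sum of the eigenspaces of $Q_j$ with eigenvalue $q\geq2r\lambda$, and let $P_j$ be the projection onto it. A unit eigenvector $u$ for such a $q$ satisfies $|Qu-qu|\leq\lambda$. So $q$ is within $\lambda$ of an eigenvalue of $Q$, and hence $q\geq\lambda^{1/9}$.

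It follows that $|Q_ku|+|P_ku|\leq\lambda|u|$ for $u\in E_j$ and $k\neq j$. Thus the $E_j$ are almost orthogonal. On the orthogonal complement of $E=\bigoplus E_j$ we have $Q\leq C\lambda$. Therefore $\dim E\geq m-d$.

Consider the points $y=\exp_{x_0}(\sum y_j)$ with $y_j\in E_j$ and $|y_j|\leq\lambda$. We identify their tangent spaces with $T_{x_0}B$ by radial parallel transport. Then
\begin{equation}\label{taylor}
v_j(y)=-Q_jy_j+O(\lambda^2).
\end{equation}
Let $W_j(y)$ be the span of the $v_k(y)$ with $k\neq j$.

\emph{Step 2.} We claim that
\begin{equation}\label{horizontal}
|P_ju|\leq C\lambda^{1/4}|u|\qquad\text{for all }u\in W_j(y).
\end{equation}
Consider the vector field $X=-\lambda^{-1/4}v_j-\frac12\nabla\,\mathrm{dist}(y,\cdot)^2$. For $k\neq j$, the function $\psi=\rho_k(y)-\rho_k$ is convex and vanishes at $y$. Together with $\ip{v_j}{v_k}\leq0$, this gives $X\psi\leq-\psi$. So $\psi\leq0$ at every point whose backward orbit under $X$ stays near $y$ for all time.

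We now find many such points. In the coordinates $\zeta\mapsto\exp_y(\lambda^{1/2}\zeta)$ with $|\zeta|\leq1$,
$$X=A\zeta+e(\zeta),\qquad A=\lambda^{-1/4}Q_j-1,\qquad \|e\|_{C^1}\leq C\lambda^{1/4}.$$
The symmetric matrix $A$ is at least $1$ on $E_j$ and at most $-\frac12$ on $E_j^\perp$. For $\zeta_0\in E_j$ with $|\zeta_0|=\frac12$, the contraction principle solves
$$\zeta(s)=e^{sA}\zeta_0+\int_0^se^{(s-\sigma)A}P_je(\zeta)\,d\sigma+\int_{-\infty}^se^{(s-\sigma)A}(1-P_j)e(\zeta)\,d\sigma$$
for $s\leq0$, with values in the unit ball. This is a backward orbit, and $|\zeta(0)-\zeta_0|\leq C\lambda^{1/4}$. At its endpoint $\rho_k\geq\rho_k(y)$ for all $k\neq j$. By concavity, $\ip{v_k(y)}{\zeta(0)}\geq0$.

Since $\zeta_0$ is arbitrary, \eqref{horizontal} holds for nonnegative combinations of the $v_k(y)$. A general $u\in W_j(y)$ is a difference $u^+-u^-$ of two such combinations with disjoint sets of indices. Obtuseness gives $|u|^2\geq|u^+|^2+|u^-|^2$, and the claim follows.

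\emph{Step 3.} Let $w_j(y)\neq0$ be the component of $v_j(y)$ orthogonal to $W_j(y)$. It depends continuously on $y$. By \eqref{taylor} and \eqref{horizontal}, $|w_j-v_j|\leq C\lambda^{5/4}$. So when $|y_j|=\lambda$,
$$\ip{w_j}{y_j}\leq-\lambda^{2+1/9}+C\lambda^{9/4}<0 .$$
The field $(P_1w_1,\dots,P_rw_r)$ therefore points inward on the boundary of the product of the balls $\{|y_j|\leq\lambda\}$. By Brouwer's theorem it has a zero $y$.

At this point, the span $W$ of $v_1,\dots,v_r$ is the orthogonal sum $W_j\oplus\R w_j$ for each $j$. So \eqref{horizontal} holds on all of $W$, for every $j$. Hence $W\cap E=0$, and $r\leq m-\dim E\leq d$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{irred}(c)]
In the equivariant charts of Section 5, the flows $g_i(t)$ are $G$-invariant on $N\times\{|x|\leq2\}$. The isotropy group acts on the tangent spaces of the $N_j$ by inequivalent nontrivial irreducible representations. So
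$$g_i=g_B+\sum_je^{2\rho_j}\gamma_j ,$$
where, at $t=-1$, $g_B$ tends smoothly to the Euclidean metric and $\rho_j\to0$. We verify the hypotheses of Lemma \ref{concave} with $\lambda=\tau_i^{-1/7}$.

\emph{Step 1: signs.} Put $v_j=\nabla\rho_j$ and $Q_j=-\nabla^2_B\rho_j$. Nonnegative curvature makes $e^{\rho_j}$ concave, and hence $\rho_j$ as well. The mixed sectional curvatures are $K_{jk}=-\ip{v_j}{v_k}\geq0$.

By Greene-Wu \cite{GW}, $(M,g_i)$ carries a smooth function $\beta$ with $\nabla^2\beta>0$. Averaging makes it $G$-invariant. Its Hessian along $N_j$ is $\ip{\nabla\beta}{v_j}$ times the metric, so $\ip{\nabla\beta}{v_j}>0$. Pairwise obtuse vectors in an open half-space are linearly independent, so the $v_j$ are independent everywhere.

\emph{Step 2: almost orthogonality.} The bundle $TN_j\wedge TN_k$ consists of eigenvectors of $Rm$, so $K_{jk}\leq C\Theta_\eps$ for a fixed small $\eps$. By Lemma \ref{mixed}, the $L^1$ norm of $K_{jk}$ on a space-time neighbourhood of $U\times\{-1\}$ is at most $C\tau_i^{-3/4}$. All its derivatives are bounded. By interpolation, its $C^2$ norm there is at most $C\tau_i^{-2/3}$.

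The Ricci flow equation gives $\Box\rho_j=-\frac12e^{-2\rho_j}$, and therefore
$$\Box K_{jk}=2\ip{\nabla^2\rho_j}{\nabla^2\rho_k}+(e^{-2\rho_j}+e^{-2\rho_k})K_{jk}.$$
Here the Hessians are taken on $M$, so that
$$\ip{\nabla^2\rho_j}{\nabla^2\rho_k}=\tr(Q_jQ_k)+\sum_ln_l\ip{v_j}{v_l}\ip{v_k}{v_l}.$$
Each term of the last sum contains a mixed curvature. So $\tr(Q_jQ_k)\leq C\tau_i^{-2/3}$. Since the $Q_j$ are nonnegative and bounded,
\begin{equation}\label{QQ}
K_{jk}\leq C\tau_i^{-2/3},\qquad |Q_jQ_k|\leq C\tau_i^{-1/3}\qquad\text{on }U,\text{ for }j\neq k .
\end{equation}

\emph{Step 3: the spectrum of $Q$.} Let $\mathcal E=\A^L_{-3/4}$. It contains $Rc$ by \eqref{l1}, and $\dim\mathcal E\leq r$ by Proposition \ref{linear}. Let $\HH$ be a complement of the constants in $\A^H_{1/2+\eta}$, with a fixed norm. It has dimension $m$. Since $Rc>0$, the map $\nabla^2:\HH\to\A^L_{-1/2+\eta}$ is injective. Put
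$$\HH_0=\{b\in\HH:\nabla^2b\in\mathcal E\},\qquad d=\dim\HH_0,$$
and fix a complement $\HH_1$ of $\HH_0$ in $\HH$.

For $b\in\HH$, let $\hat b$ be the $G$-average of $\tau_i^{-1/2}b(\cdot,-\tau_i)$. Proposition \ref{linear} gives the following for unit vectors $b$, uniformly, in the metric $g_i$ and for any small $\eta$. Averaging does not affect these statements, because the limits involved are $G$-invariant.
\begin{itemize}
\item For $b\in\HH$, we have $\tau_i^{-\eta}\leq|\nabla\hat b|\leq\tau_i^\eta$ on $U$.
\item For $b\in\HH_0$, we have $\|\nabla^2\hat b\|_{C^1(U)}\leq\tau_i^{-1/2+\eta}$.
\item For any sequence $b\in\HH_1$, there are $q_i\geq\tau_i^{-\eta}$ such that $\nabla^2\hat b/q_i$ subconverges smoothly to $\sum_j\ip{z_j}x\gamma_j$, where the $z_j\in\R^m$ are not all zero.
\end{itemize}
The eigenvalue of $\nabla^2\hat b$ along $N_j$ is $\ip{v_j}{\nabla\hat b}$, and
$$\nabla\ip{v_j}{\nabla\hat b}=-Q_j\nabla\hat b+\nabla^2\hat b(v_j).$$
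For $b\in\HH_0$ this gives $|Q\nabla\hat b|\leq C\tau_i^{-1/2+\eta}$. For $b\in\HH_1$ it gives $-Q_j\nabla\hat b/q_i\to z_j$. By \eqref{QQ}, the $z_j$ are mutually orthogonal, so $z=\sum z_j\neq0$ and $|Q\nabla\hat b|\geq c\tau_i^{-\eta}$.

Take $\eta$ small and $i$ large. Then, at every point of the unit ball, $Q$ has $d$ eigenvalues at most $\lambda^2$ and $m-d$ eigenvalues at least $\lambda^{1/10}$.

\emph{Step 4: the centre.} Let $v=\sum v_j$. For $b\in\HH_1$ we have $\ip v{\nabla\hat b}/q_i\to\ip zx$, with $z\neq0$. So the functions $\ip v{\nabla\hat b}$, $b\in\HH_1$, form a space of dimension $m-d$ that subconverges in $C^1$ to a space of linear functions of the same dimension. By the implicit function theorem they have a common zero $x_0$, with $x_0\to0$.

At $x_0$ we then have $|\ip v{\nabla\hat b}|\leq C\tau_i^{-1/2+\eta}$ for all unit $b\in\HH$. So $|v(x_0)|\leq C\tau_i^{-1/2+2\eta}$. By \eqref{QQ},
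$$\sum_j|v_j(x_0)|^2=|v(x_0)|^2+\sum_{j\neq k}K_{jk}(x_0)\leq C\tau_i^{-2/3}\leq\lambda^4 .$$

\emph{Step 5: conclusion.} Lemma \ref{concave} now gives $m\geq d\geq r$. So the injection $\nabla^2:\HH_0\to\mathcal E$ is onto, and there is a solution $f$ of the heat equation with
$$Rc=\nabla^2f\qquad\text{on }M\times(-\infty,0).$$
The Bianchi identity gives $\nabla R+2Rc(\nabla f)=0$. Hence $R+|\nabla f|^2$ is constant in space, and
$$\partial_t\nabla f=\Delta\nabla f+Rc(\nabla f)=\tfrac12\nabla R+Rc(\nabla f)=0 .$$
Thus $\partial_tg=-\Lie_{\nabla f}g$ for a fixed complete vector field $\nabla f$, up to $t=0$ by continuity. The flow is a steady gradient soliton, and its curvature is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The universal cover is again a $\kappa$-solution with Harnack. Decompose it by Lemma \ref{split}. By Theorem \ref{irred}, each noncompact irreducible factor is a steady gradient soliton with bounded curvature. So is the product of these factors with the Euclidean one. The remaining factors are compact, and their curvature is bounded because $\partial_tR\geq0$.
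\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Perelman's estimate of bounded curvature at bounded distance \cite[11.7]{P} holds in all dimensions; see \cite[Chapter 20]{C+}. So a subsequence converges smoothly to a complete, nonflat, $\kappa$-noncollapsed ancient solution with $Rm\geq0$. The matrix Harnack estimate passes to the limit. By Theorem \ref{main}, the limit has bounded curvature, so it is a $\kappa$-solution.
\end{proof}

\end{document}
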